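\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\pd}{\partial}
\newcommand{\OO}{\mathcal O}
\newcommand{\bP}{\mathbf P}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Growth of Sobolev norms for KP-II equations]{Power-law growth of Sobolev norms for KP-II equations on the three-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35Q53, 35B40}

\begin{abstract}
Generic solutions of the third and of the fifth order KP-II equation on $\T^3$ are
shown to be unbounded in the anisotropic Sobolev spaces $H^s_xH^{\sigma}_y$. Here $s$ is
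large and $0<\sigma\le\sigma_0$ with some $\sigma_0>1$, so that continuous solutions of
finite energy are included. For the fifth order equation, which is globally
well-posed, the norm exceeds $t^{cs}$ along a sequence of times. For the original KP-II
equation it either does the same or blows up in finite time. The growth is caused by one
fixed, arbitrarily small perturbation, which can be added to any smooth datum.
\end{abstract}

\maketitle

\section{Introduction and main results}

In \cite{G} Gr\"unrock solved the Cauchy problem for the dispersion generalised
Kadomtsev-Petviashvili-II (KP-II) equation
\begin{equation}\label{KP}
\left\{
\begin{array}{l}
\pd_t u-|D_x|^{\alpha}\pd_x u+\pd_x^{-1}\Delta_y u+u\pd_x u=0,\qquad (x,y)\in\T\times\T^2,\\
u(0)=u_0
\end{array}
\right.
\end{equation}
in anisotropic Sobolev spaces, locally in time for the original equation ($\alpha=2$)
and globally for $3<\alpha\le4$. The present paper concerns the behaviour of these
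solutions for large times. We treat $\alpha=2$ and the fifth order equation, $\alpha=4$.

All functions on $\T^3=(\R/2\pi\Z)^3$ will be real and of mean zero in $x$. A
\emph{mode} is a point $\xi=(k,\eta)\in\Z\times\Z^2$ with $k\neq0$, and
$p=p(\xi)=\eta/k$ is its \emph{slope}. For $u=\sum\widehat u(\xi)e^{i(kx+\eta\cdot y)}$
the norm of $H^{s,\sigma}=H^s_xH^{\sigma}_y$ is
$$\|u\|_{s,\sigma}=\big\||k|^s\lb\eta\rb^{\sigma}\widehat u\big\|_{\ell^2}.$$
The flow conserves the mass and the energy
$$M(u)=\sum|\widehat u(\xi)|^2,\qquad
E(u)=\sum(k^{\alpha}-|p|^2)|\widehat u(\xi)|^2-\frac1{3(2\pi)^3}\int u^3 .$$
Since $E$ is indefinite, nothing prevents mass from moving to higher and higher
frequencies. Whether this really happens for dispersive equations on tori, and how fast,
is a well known question of Bourgain \cite{B00}. We show that it does happen for
\eqref{KP}, for generic data and at a polynomial rate.

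Let us recall what is needed from \cite[Theorems 6 and 7]{G}. Assume $s\ge\frac12$,
$\sigma>0$ if $\alpha=2$, and $s,\sigma\ge0$ if $\alpha=4$. Then for
$u_0\in H^{s,\sigma}$ there is a solution, unique in a Bourgain space and continuous
with values in $H^{s,\sigma}$, on a time interval determined by $\|u_0\|_{s,\sigma}$. It
depends continuously on $u_0$. The norms in the underlying bilinear estimates
\cite[Lemmas 2 and 3]{G} involve only $|\widehat u|$. So the inequality
$\lb a+b\rb^r\ls\lb a\rb^r+\lb b\rb^r$, applied first in $k$ and then in $\eta$, gives
persistence of regularity in the usual way. Consequently the maximal time of existence
$T^*$ does not depend on $(s,\sigma)$, and $M$ and $E$ are conserved for data in
$H^{2,1}$. If $\alpha=4$, then $T^*=\infty$. If $T^*<\infty$, then
$\|u(t)\|_{s,\sigma}\to\infty$ as $t\to T^*$.

Our main result is the following.

\begin{theorem}\label{main}
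Let $\alpha\in\{2,4\}$. There exist $s_0\ge2$, $\sigma_0\in(1,2)$ and functions
$g\in H^{0,\sigma_0}$ of arbitrarily small norm, with $\widehat g$ supported in
$\{|k|\le4\}$, which have the following property. Let $f\in H^{s_0,2}$ be arbitrary and
let $u$ solve \eqref{KP} with $u_0=f+g$. Then either $T^*<\infty$, or for all
sufficiently large $T$
\begin{equation}\label{growth}
\sup_{0\le t\le T}\|u(t)\|_{s,0}\ge T^{2s/s_0}\qquad\text{for every }s\ge s_0 .
\end{equation}
\end{theorem}

No smallness of $f$ is required. If $f$ is smooth, then $u$ has finite energy, and $u$
is continuous together with all its $x$-derivatives. Since $f$ is arbitrary, a category
argument leads to

\begin{theorem}\label{generic}
Let $\alpha\in\{2,4\}$, $s\ge s_0$ and $0<\sigma\le\sigma_0$. For $\alpha=4$ we also
admit $\sigma=0$. Then the data for which
$$T^*<\infty\qquad\text{or}\qquad
\limsup_{t\to\infty}\,t^{-s/s_0}\|u(t)\|_{s,\sigma}=\infty$$
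form a dense $G_{\delta}$ subset of $H^{s,\sigma}$. In the Fr\'echet space
$\bigcap_sH^{s,\sigma}$ the same is true simultaneously for all integers $s\ge s_0$.
\end{theorem}

Thus a generic solution of the original KP-II equation on $\T^3$ blows up in finite or
infinite time, however small its datum is. For the fifth order equation the growth is
also at most polynomial.

\begin{theorem}\label{upper}
Let $\alpha=4$, $s\ge1$, $0<\delta<\frac12$ and $u_0\in H^{s,0}$. Then
$\|u(t)\|_{s,0}\ls(1+t)^{s/\delta}$. Hence for $s\ge s_0$ and generic $u_0\in H^{s,0}$
$$\frac s{s_0}\le\limsup_{t\to\infty}\frac{\log\|u(t)\|_{s,0}}{\log t}\le2s .$$
\end{theorem}

Section 2 contains the arithmetic part of the argument. Theorem \ref{main} is proved in
section 3, and the other two theorems in section 4. Before that we comment on the
results and on related work.

1. The periodic KP-II equation has mostly been studied with regard to well-posedness, see
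\cite{B93}, \cite{HST} for $\T^2$ and \cite{ST}, \cite{G} for $\T^3$. We do not know of
an earlier example of a real periodic solution with unbounded Sobolev norms. On $\R^3$ the
picture is quite different, since small solutions are global and scatter by a theorem of Koch
and Li \cite{KL}.

2. Polynomial upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{S}, and the
one in Theorem \ref{upper} follows by their method from an estimate in \cite{G}. For the
cubic Schr\"odinger equation on $\T^2$, large but finite growth was obtained by
Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, and with time estimates by
Guardia and Kaloshin \cite{GK}. Unbounded orbits were found by Hani \cite{H} for
truncated nonlinearities, by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} on
$\R\times\T^2$, and by G\'erard and Grellier \cite{GG} for generic solutions of the
integrable Szeg\H{o} equation. In recent preprints Chen constructs infinite cascades for the
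half-wave equation on $\T$ \cite{C1} and for the cubic Schr\"odinger equation on $\T^2$
\cite{C2}.

3. The function $g$ is a sum of pieces $g_N$. Each of them consists of $O(N)$ \emph{pump} modes with
$|k|\le4$ and of a much weaker \emph{signal}. Through a chain of exact four-wave
resonances the pumps lift the signal to $x$-frequency $N$, in a time polynomial in $N$.
The Galilean symmetry $\eta\mapsto\eta+k\bP$ allows us to place the chain so far away that
the rest of the solution acts on it essentially as a translation in $x$. To see this we need
only the two conservation laws and the assumption that frequency $N$ has not been
reached yet. No information on the orbit of $f$ is used. The idea of a chain of
resonances without unwanted interactions comes from \cite{CKSTT}, and the passage from
instability to generic growth from \cite{H}, \cite{GG}. The signal sees the pumps as a
time dependent potential, as in the linear examples of \cite{B99}. Our normal form is
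differentiation by parts, cf. \cite{BIT}.

4. The second transverse variable is essential. To leading order the coupling of four
resonant waves is proportional to the squared area of a triangle formed by their slopes
(Lemma \ref{coupling}). In two dimensions this area is zero, in accordance with the
integrability of the KP-II equation there, cf. \cite{ZS}.

5. Several questions remain open. The number $s_0$ produced by the proof is very large, and
we have no result for small $s$. Our data are smooth in $x$, but not in $y$. For
$\alpha=2$ we cannot decide whether $T^*<\infty$ actually occurs.

\section{A chain of resonant quartets}

Let $N$ be a large integer. We write $X\la Y$ or $X=\OO(Y)$ if $|X|\le N^CY$ for all
sufficiently large $N$, with an absolute constant $C$. By $X\approx Y$ we mean
$X\la Y\la X$. We put
$$\theta=\tfrac1{100},\qquad D=N^A,\qquad R=D^{1/8}.$$
The finitely many exponents $C$ that occur below do not depend on $A$. We fix the integer
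$A$ so large that each of these factors $N^C$ is at most $D^{1/1000}$.

The phase function of \eqref{KP} is $\phi(\xi)=k^{\alpha+1}-k|p|^2$. For $k_1+k_2\neq0$ let
$\Omega(\xi_1,\xi_2)=\phi(\xi_1+\xi_2)-\phi(\xi_1)-\phi(\xi_2)$ and
\begin{equation}\label{m}
m(\xi_1,\xi_2):=\frac{k_1+k_2}{\Omega(\xi_1,\xi_2)}
=\frac{(k_1+k_2)^2}{k_1k_2\,(|p_1-p_2|^2+\gamma)} ,
\end{equation}
where $\gamma=3(k_1+k_2)^2$ for $\alpha=2$ and
$\gamma=5(k_1+k_2)^2(k_1^2+k_1k_2+k_2^2)$ for $\alpha=4$. If $k_1+k_2=0$ we set $m=0$.
The function $m$ is symmetric and even. For $|k_1|,|k_2|\ls N$ and $k_1+k_2\ne0$ we have
\begin{equation}\label{size}
|\Omega|\approx|m|^{-1}\approx\lb p_1-p_2\rb^2,\qquad
p_1-p(\xi_1+\xi_2)=\frac{k_2(p_1-p_2)}{k_1+k_2}.
\end{equation}

By a \emph{quartet} we mean a tuple $(\xi_1,\dots,\xi_4)$ of modes with $1\le k_j\le N$ and
$$\xi_1+\xi_2=\xi_3+\xi_4,\qquad\phi(\xi_1)+\phi(\xi_2)=\phi(\xi_3)+\phi(\xi_4).$$
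Its \emph{sides} are $\{\xi_1,\xi_2\}$ and $\{\xi_3,\xi_4\}$. Either they are equal, and then
the quartet is called \emph{trivial}, or they are disjoint. We define
$$\Delta=\max_{i,j}|p_i-p_j|,\qquad V=m(\xi_1,\xi_2)+m(\xi_1,-\xi_3)+m(\xi_2,-\xi_3).$$
On a quartet $m(\xi_1,\xi_2)=m(\xi_3,\xi_4)$ and $m(\xi_1,-\xi_3)=m(\xi_4,-\xi_2)$. So
$V$ does not change if we permute the modes within a side or exchange the sides. Adding
the same vector to all slopes preserves the two defining relations as well as $V$.

With $S_{ij}=k_ik_j|p_i-p_j|^2$ and $k_4=k_1+k_2-k_3$, elimination of $\xi_4$ turns the resonance condition into
\begin{equation}\label{G}
G:=S_{12}-S_{13}-S_{23}
-k_4\big(k_1^{\alpha+1}+k_2^{\alpha+1}-k_3^{\alpha+1}-k_4^{\alpha+1}\big)=0 .
\end{equation}
In terms of the \emph{weights} $(\kappa_1,\kappa_2,\kappa_3)=(k_1,k_2,-k_3)$ the first three
terms are $\sum_{i<j}\kappa_i\kappa_j|p_i-p_j|^2$.

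\begin{lemma}\label{quadri}
Every quartet satisfies $\Delta\la\lb p_1-p_2\rb$ and $|V|\la\lb\Delta\rb^{-2}$. Moreover
$$\sum_{\rm quartets}\lb\Delta\rb^{2-\theta}\,|V|\prod_{j=1}^4|f_j(\xi_j)|
\la\prod_{j=1}^4\|f_j\|_{\ell^2}.$$
\end{lemma}

\begin{proof}
By \eqref{size} we have $\lb p_3-p_4\rb\approx\lb p_1-p_2\rb$, and all four slopes differ by
$\OO(\lb p_1-p_2\rb)$ from that of $\xi_1+\xi_2$. This gives the first claim and
$m(\xi_1,\xi_2)=\OO(\lb\Delta\rb^{-2})$. The other two terms of $V$ either vanish or are
estimated in the same way.

Now let $\lb\Delta\rb\sim L$, and fix $\xi_1+\xi_2$, $\phi(\xi_1)+\phi(\xi_2)$ and $k_1$.
Then $\xi_1$ is determined by the vector $k_1k_2(p_1-p_2)\in\Z^2$, whose length is prescribed and
$\OO(L)$. A positive integer $r$ has $O_{\nu}(r^{\nu})$ representations as a sum of two
squares, for any $\nu>0$ \cite[Theorem 338]{HW}. So there are $\OO(L^{\theta/2})$ pairs
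$(\xi_1,\xi_2)$, and likewise $\OO(L^{\theta/2})$ pairs $(\xi_3,\xi_4)$. By Cauchy-Schwarz this part of the sum is
$\OO(L^{-\theta/2}\prod\|f_j\|_{\ell^2})$, and we sum over dyadic $L$.
\end{proof}

\begin{lemma}\label{coupling}
\begin{enumerate}[(a)]
\item If a nontrivial quartet has $\xi_1=\xi_2$ and $k_1\in\{1,2,4\}$, then $V=0$.
\item If $|p_i-p_j|\approx D$ for $i\ne j$ and $|(p_1-p_3)\wedge(p_2-p_3)|\approx D^2$,
then $V>0$ and $V\approx D^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After subtracting $p_1$ from all slopes we may assume $\xi_1=\xi_2=(k,0)$ and
$\xi_{3,4}=(k\pm j,\pm\eta)$, with $\eta\in\mathbb Q^2$ and $0\le j<k$. For $j=0$ the
quartet is trivial, so let $j\ge1$. If $\alpha=2$, resonance means
$|\eta|^2=3j^2(k^2-j^2)$. Then \eqref{m} gives $m(\xi_1,\xi_1)=\frac1{3k^2}$ and
$m(\xi_1,-\xi_3)=-\frac1{6k^2}$, so $V=0$. If $\alpha=4$, it means
$|\eta|^2=5j^2(k^2-j^2)(2k^2+j^2)$. The possible values are
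$$3^3\cdot5,\qquad3^2\cdot5^2\cdot11,\qquad2^6\cdot3^3\cdot5,\qquad3^2\cdot5\cdot7\cdot41,$$
and none of them is a sum of two rational squares.

(b) Put $X=S_{13}$, $Y=S_{23}$. By \eqref{G} we have $S_{12}=X+Y+\OO(1)$. So up to an error
$\OO(D^{-4})$ the number $V$ equals
$$\frac{(k_1+k_2)^2}{X+Y}-\frac{(k_1-k_3)^2}{X}-\frac{(k_2-k_3)^2}{Y}
=\frac{4k_1k_2XY-\big((k_2-k_3)X+(k_1-k_3)Y\big)^2}{XY(X+Y)} .$$
By Heron's formula the last numerator is
$4(k_1k_2k_3)^2|(p_1-p_3)\wedge(p_2-p_3)|^2+\OO(D^2)$.
\end{proof}

The next lemma provides quartets in which two modes of bounded $x$-frequency raise the
frequency of a third one. It rests on two results about a nonsingular integral quadratic
form $\mathcal Q$ in four variables and an integer $n\neq0$.
\begin{enumerate}[(i)]
\item If $\mathcal Q$ is indefinite and represents $n$ over the $\ell$-adic integers $\Z_\ell$ for all primes
$\ell$, then it represents $n$ over $\Z$ \cite[Ch.~9, Theorem 1.5]{Ca}.
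\item If $\mathcal Q$ represents $n$ over $\Z$, and $H$ bounds $|n|$ and the moduli of the coefficients,
then there is a representation by integers of size $O(H^{84})$ (Dietmann \cite{D}).
\end{enumerate}
We identify $\R^2$ with $\C$ and $\Z^2$ with $\Z[i]$.

\begin{lemma}\label{block}
Let $h\in\{1,2\}$, $4\le k\le N-h$ and $3\nmid k(k+h)$. Then there is a quartet with
$x$-frequencies $(k,2h,k+h,h)$ such that $p_1=0$, $p_3\in\Z^2$, the assumptions of
Lemma \ref{coupling}(b) hold, and
\begin{equation}\label{dir}
|(p_2-p_4)\cdot\delta|\ga D^{1/2}\qquad\text{for }\delta\in\Z^2,\ 0<|\delta|\le D^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
For $e,f\in\Z[i]$ put $F=(1+i)f$, $Z=(k+h)e$ and
$$\xi_1=(k,0),\quad\xi_2=(2h,F+2Z),\quad\xi_3=(k+h,Z),\quad\xi_4=(h,F+Z).$$
With $d=k(k+h)$, this is a quartet if and only if
\begin{equation}\label{dio}
|f|^2-d|e|^2=n:=\begin{cases}3h^2(d-2h^2),&\alpha=2,\\
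5h^2(d-2h^2)(d+3h^2),&\alpha=4.\end{cases}
\end{equation}
Note that $n>0$. We first solve \eqref{dio} over $\Z_{\ell}$.

For odd $\ell$ every unit is a sum of two squares. So we can take $e=0$ or $e=1$, unless
$\ell$ divides both $d$ and $n$. In that case $\ell\mid30$, hence $\ell=5$, and in $\Z_5$
every element is a sum of two squares.

In $\Z_2$ all numbers congruent to $1$ mod $4$ or to $2$ mod $8$ are sums of two squares.
If $h=1$, then $d$ is even, and $n+d$ equals $4d-6$ or $5d^2+6d-30$. This is $2$ mod $8$,
so $e=1$ will do. If $h=2$ and $k$ is even, a $2$-adic solution $(f,e)$ for the pair $(k/2,1)$ gives
the solution $2^{\alpha/2}(2f,e)$. If $h=2$ and $k$ is odd, then $-d\equiv1$ mod $4$ is
the norm of a unit of $\Z_2[i]$. So the form is equivalent to a sum of four squares and represents $n$.

By (i) and (ii) there is an integer solution of size $\OO(1)$, whose components we may
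take nonnegative. Write the form as $(f_1^2-de_2^2)+(f_2^2-de_1^2)$. The number
$$2k+1+2\sqrt d\quad(h=1),\qquad k+1+\sqrt d\quad(h=2)$$
is a unit of norm one in $\Z[\sqrt d]$ and lies in $[2,5N]$. Multiplying $f_1+\sqrt de_2$
or $f_2+\sqrt de_1$ by it we get new solutions. After one such step $f$ and $e$ are both
nonzero, and after permuting their components we have $f_1,e_1>0$. By further steps we
arrange that
$$f_1+\sqrt de_2\in[D,5ND],\qquad f_2+\sqrt de_1\in[D^{1/2},5ND^{1/2}].$$
The norms of these two numbers are still $\OO(1)$. Hence $f_1\approx e_2\approx D$ and
$f_2\approx e_1\approx D^{1/2}$, so that $|F|\approx|e|\approx D$ and $|F\wedge e|\approx D^2$.

Now $p_3-p_1=e$, and each of the other differences of slopes has the form
$\lambda F+\lambda'e$ with $|\lambda|\ge\frac14$. Also $p_2\wedge p_3=F\wedge e/(2h)$. This gives
the assumptions of Lemma \ref{coupling}(b). Finally $p_4-p_2=F/(2h)$ and
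$F\cdot\delta=f_1(\delta_1+\delta_2)+f_2(\delta_2-\delta_1)$, which implies \eqref{dir}.
\end{proof}

\begin{prop}\label{chain}
There exist $J<2N$, \emph{signal modes} $\zeta_0,\dots,\zeta_J$ with $x$-frequencies
$4=n_0\le\dots\le n_J$, where $n_J\in\{N-1,N\}$, and \emph{pumps} $a_1,b_1,\dots,a_J,b_J$ with
$x$-frequencies in $\{1,2,4\}$, such that the following holds.
\begin{enumerate}[(a)]
\item The slopes of all these modes are $\OO(D)$, and their mutual distances are $\approx D$.
\item Each $(\zeta_{j-1},a_j,\zeta_j,b_j)$ is a quartet, with coefficient
$0<V_j\approx D^{-2}$.
\item Suppose that two members of a nontrivial quartet are different pumps, and that a
third one is a signal mode or has its slope within distance $R$ of the slope of a pump.
Then, up to the symmetries, it is one of the quartets in (b).
\end{enumerate}
\end{prop}

\begin{proof}
List the integers in $[4,N]$ that are not divisible by $3$. For the $r$-th pair of
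consecutive ones take the quartet from Lemma \ref{block}, and add $q_r\in\Z[i]$ to all of
its slopes. We call the result the $r$-th \emph{block}. Its first and third members are
signal modes, the other two are pumps.

The last signal mode of block $r$ and the first one of block $r+1$ have the same
$x$-frequency $n\ge5$. Let $p',p''$ be their slopes. We fix the classes of the $q_r$ modulo
$2$ so that always $p''-p'\in2\Z[i]$. Then we introduce two more pumps with $x$-frequency $1$ and slopes
$$p'+c_{\pm}(p''-p'),\qquad c_{\pm}=\tfrac12(1\pm n+iN^3).$$
Since $c_+-c_-=|c_+|^2-|c_-|^2=n$, they form a quartet with the two signal modes. We call it a
\emph{link}. The quartets in (b) are the blocks and links, in alternating order.

Choose the $q_r$ independently and uniformly among the $D^2$ points of their class in $[0,2D)^2$.
Every slope is the sum of a constant and of a complex linear \emph{form} in $q=(q_r)$. This
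form is $q_r$ for the members of block $r$, and $(1-c_{\pm})q_r+c_{\pm}q_{r+1}$ for the
pumps of a link. The difference of two distinct forms has a coefficient of modulus at least
$\frac12$. So the corresponding slopes are closer than $DN^{-2}$ with probability $O(N^{-4})$.
There are $O(N^2)$ pairs, and modes with equal forms are separated by Lemma \ref{block}. Thus (a) holds
with probability $1-o(1)$. Then (b) follows from Lemma \ref{coupling}(b), which applies to
the links because $\operatorname{Im}c_+=N^3/2$.

For (c) consider the list consisting of the signal modes and of all formal modes with an
$x$-frequency $k\in[1,N]$ and a slope $p(a)+\delta$. Here $a$ is a pump,
$\delta\in\frac1{4k}\Z^2$ and $|\delta|\le R$. Such a mode has the same form as $a$. There are
$\OO(R^2)$ ordered triples made of two different pumps $a,b$ and an entry $\xi$ of the list.
For each of them the function $G$ from \eqref{G} is a polynomial of degree at most two in
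the real and imaginary parts of $q$. If it is not the zero polynomial, it vanishes with probability at most $2/D$
(Schwartz-Zippel lemma). Hence we can fix $q$ such that (a) holds and none of the nonzero
polynomials vanishes at $q$.

Now take a quartet as in (c). By the symmetries we can move the three distinguished members
$a,b,\xi$ to the first three positions, in some order. Their polynomial $G$ then vanishes identically. We distinguish
four cases according to their forms.

{\bf Case a:} The forms are affinely independent over $\C$. Then $p_1-p_3$ and $p_2-p_3$
can be varied freely, and $G$ contains the mixed term $-2k_1k_2(p_1-p_3)\cdot(p_2-p_3)$.
So this case does not occur.

{\bf Case b:} Exactly two forms coincide, say those with indices $i$ and $j$. Then
$\kappa_i|p-p_i|^2+\kappa_j|p-p_j|^2$ must be independent of $p$. This forces
$\kappa_i=-\kappa_j$ and $p_i=p_j$, so the quartet would be trivial.

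{\bf Case c:} All forms coincide. Then $a,b$ are the pumps of one block. Suppose first that $\xi$ is a signal
mode of that block. If the signs of the weights are those inherited from the block, the
quartet is this block. Otherwise we add \eqref{G} for the two choices of signs and obtain
$S_{ij}=\OO(1)$ for some $i\neq j$, which contradicts (a).

So let $|p(\xi)-p(a)|\le R$, say. Then
$$G=\kappa_b\big(\kappa_a|p(a)-p(b)|^2+\kappa_{\xi}|p(\xi)-p(b)|^2\big)+\OO(R^2).$$
If $\kappa_a+\kappa_{\xi}\neq0$, then $|G|\ga D^2$. Otherwise $\xi-a=(0,\delta)$, where
$\delta\in\Z^2$ is nonzero because the quartet is nontrivial. Then \eqref{dir} gives
$|G|\ga D^{1/2}$. Both are impossible.

{\bf Case d:} The forms are distinct and affinely dependent. The smallest index $r$
that occurs in one of them then occurs in two of them. So all three are of the type
$(1-c)q_r+cq_{r+1}$ with $c\in\{0,1,c_+,c_-\}$. Denote the three values by $c,c',c''$, where
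$\{c',c''\}$ is $\{0,1\}$ or $\{c_+,c_-\}$, and the corresponding weights by $\kappa,\kappa',\kappa''$.
The quadratic part of $G$ is $|q_{r+1}-q_r|^2$ times a coefficient
$\frac14\kappa(\kappa'+\kappa'')N^6+O(N^4)$. Hence $\kappa''=-\kappa'$ and $\kappa>0$. Since
$|c-c'|^2-|c-c''|^2=\pm n$, the vanishing of the coefficient now reads
\begin{equation}\label{cased}
\kappa'|c'-c''|^2=\pm n\kappa ,
\end{equation}
with a sign determined by $c,c',c''$.

At least one of $c',c''$ belongs to $a$ or $b$, so $|\kappa'|\le4<n$. This excludes
$\{c',c''\}=\{0,1\}$. In the other case $|\kappa'|=1$ and $\kappa=n\ge5$. So $a,b$ are the
pumps of the link, and $\xi$ has the same form and $x$-frequency as one of its signal
modes $\zeta$. The signs of the weights are determined by \eqref{cased}, so they are those
inherited from the link. Subtracting the polynomial of $a,b,\zeta$, which is zero, we get
$$G=\pm2n\,(p(\xi)-p(\zeta))\cdot(p(a)-p(b)).$$
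The first difference does not depend on $q$, and the second one can be varied freely. Hence
$\xi=\zeta$, and the quartet is the link.
\end{proof}

\section{Proof of Theorem \ref{main}}

We introduce the parameters
$$\tau_0=D^{2+\theta},\quad\beta=D^{-10},\quad\rho=\beta^{-4},\quad Q=\rho^2,\quad
P=Q^{40},\quad\e=\frac1{NP}.$$
Thus $P=N^B$ with $B=3200A$. We set $s_0=1000B$ and $\sigma_0=1+\frac1{4B}$. Furthermore let
$$\bP=(Q^{40},Q^{20}),\qquad\xi^*=(k,\eta+k\bP),\qquad
W=\{\xi:1\le k\le N,\ |p|\le Q^3\}.$$
The first step is to show that the Fourier coefficients on the shifted set $W^*$ obey an almost closed
system, as long as the solution has not reached $x$-frequency $N$.

\begin{lemma}\label{reduction}
Let $u\in C([0,P^3],H^{s_0,1})$ solve \eqref{KP}, with $M(u)+|E(u)|\le N$ and
\begin{equation}\label{hyp}
\|u(t)\|_{s_0,0}\le N^{s_0/2}\qquad(0\le t\le P^3).
\end{equation}
Then there are $c\in\R$ and $z\in C^1([0,\tau_0],\C^W)$ with $\|z\|_{\ell^2}\la1$ such that
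\begin{equation}\label{close}
z_{\xi}(\e^2t)=\e^{-1}e^{it(ck-\phi(\xi^*))}\widehat u(\xi^*,t)+\OO(P^{-1})\qquad(\xi\in W),
\end{equation}
and such that for $\xi\in W$ with $|p|\le Q$
\begin{equation}\label{res}
z_{\xi}'=-\frac{ik}2\sum Vz_{\xi_1}z_{\xi_2}\overline{z_{\xi_3}}+\OO(Q^{-1}).
\end{equation}
The sum extends over all quartets $(\xi_1,\xi_2,\xi_3,\xi)$ in $W$.
\end{lemma}

\begin{proof}
{\bf Step 1: A priori bounds.} Let $u_k(y)$ be the Fourier coefficients with respect to $x$. By
\eqref{hyp},
\begin{equation}\label{tail}
\|u_k\|_{L^2}\le|k|^{-10}P^{-400}\qquad(|k|>N).
\end{equation}
Put $\Theta=\|\lb p\rb\widehat u\|_{\ell^2}$, so that $\|u_k\|_{H^1}\le|k|\Theta$. The
Gagliardo-Nirenberg inequality on $\T^2$ gives
$$\|u\|_{L^3}\ls\sum_k\|u_k\|_{L^2}^{2/3}\|u_k\|_{H^1}^{1/3}\la\Theta^{1/3}.$$
So the conservation of $E$ implies $\Theta^2\la1+\Theta$, that is $\Theta\la1$.

Let $\Lambda=\{\xi:0<|k|\le2N,\ |\eta|\le P^{100}\}$. From
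$\|u_k\|_{L^4}^2\ls\|u_k\|_{L^2}\|u_k\|_{H^1}$ we see that $\|u\|_{L^4}\la1$, and that the
part of $u$ with frequencies outside $\Lambda$ is $\OO(P^{-50})$ in $L^4$. Define
$v_{\xi}=e^{-it\phi(\xi)}\widehat u(\xi)$ on $\Lambda$ and $v=0$ elsewhere. Then on $\Lambda$
$$\pd_tv_{\xi}=\mathcal N_{\xi}+e_{\xi},\qquad
\mathcal N_{\xi}=-\frac{ik}2\sum_{\xi_1+\xi_2=\xi}e^{-it\Omega(\xi_1,\xi_2)}v_{\xi_1}v_{\xi_2},\qquad
\|e\|_{\ell^2}\la P^{-50}.$$
We have $\|\lb\eta\rb v\|_{\ell^2}\la1$ and $\sum_{\Lambda}\lb\eta\rb^{-2}\ls N\log P\la1$.
By the inequalities of Cauchy-Schwarz and Young, the function $w=|v|+|\mathcal N|$ on
$\Lambda$ satisfies
\begin{equation}\label{w}
\|w\|_{\ell^1}+\|\lb\eta\rb w\|_{\ell^2}\la1 .
\end{equation}
Call a mode \emph{high} if $|\eta|\ge P/6$. On the high modes $w$ has $\ell^2$-norm $\OO(P^{-1})$.
All multilinear expressions below have coefficients $\OO(1)$. So those containing a factor $e$
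are $\OO(P^{-50})$.

{\bf Step 2: Removal of the quadratic terms.} For $\xi\in\Lambda$ with $|p-\bP|\le Q^3$ let
$$\widetilde v_{\xi}=v_{\xi}-\frac12\sum_{\xi_1+\xi_2=\xi}m(\xi_1,\xi_2)
e^{-it\Omega(\xi_1,\xi_2)}v_{\xi_1}v_{\xi_2}.$$
Using $(k-k_3)\,m(\xi-\xi_3,\xi_3)=-k\,m(\xi,-\xi_3)$ we obtain
\begin{equation}\label{cubic}
\pd_t\widetilde v_{\xi}=-\frac{ik}2\sum_{\substack{\xi_1+\xi_2+\xi_3=\xi\\ \xi_1+\xi_2\in\Lambda}}
m(\xi,-\xi_3)e^{-it\Phi}v_{\xi_1}v_{\xi_2}v_{\xi_3}+\OO(P^{-50}),
\end{equation}
where $\Phi=\phi(\xi)-\sum_j\phi(\xi_j)=\Omega(\xi_1,\xi_2)-\Omega(\xi,-\xi_3)$. Put
$d=|p-p_3|$ and $d'=|p_1-p_2|$. By \eqref{size} the two terms of $\Phi$ have moduli
$\approx\lb d'\rb^2$ and $\approx\lb d\rb^2$, and $m(\xi,-\xi_3)=\OO(\lb d\rb^{-2})$.
Hence, for $L\ge0$ and $w_j\ge0$ on $\Lambda$,
\begin{equation}\label{tri}
\sum_{\substack{\xi_1+\xi_2+\xi_3=\xi\\ d\ge L}}|m(\xi,-\xi_3)|\prod_{j=1}^3w_j(\xi_j)\la
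\begin{cases}\lb L\rb^{-1}\|w_1\|_{\ell^2}\|w_2\|_{\ell^2}\|w_3\|_{\ell^2},\\
\lb L\rb^{-2}\|w_1\|_{\ell^2}\|w_2\|_{\ell^2}\|w_3\|_{\ell^1}.\end{cases}
\end{equation}
Here $m$ is estimated in $\ell^2_{\xi_3}$ for the first bound and in $\ell^{\infty}$ for the second. In the second bound any of
the three factors may carry the $\ell^1$-norm.

At least one of $\xi_1,\xi_2,\xi_3$ is high. If $d\le P/Q^2$, then by \eqref{size} the slopes of
$\xi_3$ and of $\xi_1+\xi_2$ have modulus at least $P/2$. So $\xi_3$ and one of $\xi_1,\xi_2$ are high. If in
addition $d'\le P/Q$, then all three are high.

Splitting \eqref{cubic} at $d=P/Q^2$, and in the same way the sum in the definition of
$\widetilde v_{\xi}$ at $|p_1-p_2|=P/Q^2$, we find
\begin{equation}\label{slow}
|v_{\xi}|\la P^{-1},\qquad|\widetilde v_{\xi}-v_{\xi}|+|\pd_t\widetilde v_{\xi}|\la P^{-2}+Q^4P^{-3}\la P^{-2}.
\end{equation}

{\bf Step 3: The cubic terms.} Now let $1\le k\le N$ and $|p-\bP|\le Q$. We call an expression
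\emph{negligible} if it has the form $\pd_tr+\OO(Q^{-1}P^{-3})$ with $r=\OO(P^{-2})$. On a
part of the sum \eqref{cubic} where $\Phi\neq0$ we can write $e^{-it\Phi}=i\Phi^{-1}\pd_te^{-it\Phi}$ and
differentiate by parts. Both resulting terms are then bounded, up to $\OO(P^{-50})$, by a multiple of
$N\sum|\Phi|^{-1}|m|\,w_{\xi_1}w_{\xi_2}w_{\xi_3}$. We go through the cases, using \eqref{w} and \eqref{tri}.

{\bf Case a:} $d>P/Q^2$.

{\bf Subcase a.a:} Two of the $\eta_j$ have modulus at least $Q^5$. The contribution is
$\OO(Q^4P^{-2}\cdot P^{-1}\cdot Q^{-5})$, hence negligible.

{\bf Subcase a.b:} Only one of the three modes, say $\xi'$, has $|\eta'|\ge Q^5$, and
$\xi'\neq\xi$. Here $|\eta-\eta'|\le2Q^5$ and $\Phi=\phi(\xi)-\phi(\xi')+\OO(Q^{10})$. If
$k'\neq k$, then $|\Phi|\ga P^2$. If $k'=k$, then $\Phi=2\bP\cdot(\eta'-\eta)+\OO(Q^{10})$, so
$|\Phi|\ge Q^{20}$ by the choice of $\bP$. Differentiation by parts gives the negligible bound
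$\OO(Q^{-16}P^{-3})$.

{\bf Subcase a.c:} As before, but $\xi'=\xi$. Since $k_1+k_2\ne0$, we have
$\{\xi_1,\xi_2\}=\{\xi,-\xi_3\}$. By \eqref{tail} the contribution is, up to a negligible error,
$$-ikv_{\xi}\sum_{|k_3|\le N,\ |\eta_3|<Q^5}m(\xi,-\xi_3)|v_{\xi_3}|^2 .$$
In this range \eqref{m} and $(k+k_3)^2-(k-k_3)^2=4kk_3$ yield
$$m(\xi,\xi_3)+m(\xi,-\xi_3)=4|\bP|^{-2}+\OO(Q^5P^{-3}).$$
Moreover $|v_{-\xi_3}|=|v_{\xi_3}|$, and the mass outside this range is $\OO(Q^{-10})$. So the
contribution is $-ickv_{\xi}$ plus a negligible term, where $c=2M(u)|\bP|^{-2}$ is independent of $t$ and $\xi$.

{\bf Case b:} $d\le P/Q^2$.

{\bf Subcase b.a:} $d'>P/Q$. Two modes are high and $|\Phi|\ga P^2Q^{-2}$. Differentiation by
parts gives $\OO(Q^2P^{-4})$.

{\bf Subcase b.b:} $d'\le P/Q$ and $d>Q$. All modes are high, and the first bound in \eqref{tri} gives
$\OO(Q^{-1}P^{-3})$.

{\bf Subcase b.c:} $Q^2<d'\le P/Q$ and $d\le Q$. All modes are high and $|\Phi|\ga Q^4$.
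Differentiation by parts gives $\OO(Q^{-4}P^{-3})$.

{\bf Subcase b.d:} $d'\le Q^2$ and $d\le Q$. There are $\OO(Q^6)$ terms. All slopes lie within
$Q^3$ of $\bP$, so that \eqref{slow} applies to each factor. If $\Phi\neq0$, then $|\Phi|\ga1$,
because $kk_1k_2k_3\Phi$ is an integer. In these terms we first replace $v$ by $\widetilde v$ and
then differentiate by parts. The result is $\pd_t\OO(Q^6P^{-3})+\OO(Q^6P^{-4})$, which is negligible.

{\bf Step 4: Conclusion.} It remains to consider the terms of subcase b.d with $\Phi=0$. By \eqref{tail} we may drop
those with some $|k_j|>N$, and then all $\xi_j$ lie in $\pm W^*$. Conversely, take a triple in $\pm W^*$ with
$\Phi=0$ and $m(\xi,-\xi_3)\neq0$. It satisfies $\lb d'\rb\approx\lb d\rb$, so it belongs to
subcase b.d or b.b. Since the latter was estimated absolutely, we may sum over all
triples in $\pm W^*$ with $\Phi=0$.

For positive $x$-frequencies $\Omega$ is positive. So in such a triple exactly one $k_j$ is negative.
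Adding up its three possible positions and using $v_{-\xi}=\overline{v_{\xi}}$, we obtain a sum over
the quartets $(\xi_1,\xi_2,\xi_3,\xi)$ in $W^*$, with the coefficient
$m(\xi,\xi_3)+m(\xi,-\xi_1)+m(\xi,-\xi_2)=V$. Altogether there are $r_{\xi}=\OO(P^{-2})$ with
$$\pd_t(v_{\xi}+r_{\xi})=-ickv_{\xi}-\frac{ik}2\sum Vv_{\xi_1}v_{\xi_2}\overline{v_{\xi_3}}+\OO(Q^{-1}P^{-3}).$$
Put $r_{\xi}=0$ for $|p-\bP|>Q$, so that $\|r\|_{\ell^2}\la QP^{-2}$. By Lemma \ref{quadri} we may replace $v$
by $v+r$ on the right. Since $\e^{-2}\tau_0\le P^3$, the function
$z_{\xi}(\e^2t)=\e^{-1}e^{ickt}(v_{\xi^*}+r_{\xi^*})(t)$ has all the required properties.
\end{proof}

Next we show that \eqref{res} moves the signal along the chain of Proposition \ref{chain}. Gronwall's
inequality is useless on an interval of length $\tau_0$. Instead we exploit the nonlinear frequency shift of
the pumps, which keeps them from decaying into other modes.

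\begin{lemma}\label{transport}
There is $z^0\in\C^W$, supported on the pumps and on $\zeta_0$, with entries of size $O(1)$ and
with the following property. If $z$ is as in Lemma \ref{reduction} and $\|z(0)-z^0\|_{\ell^2}\le\beta^4$, then
$$\max_{0\le\tau\le\tau_0}|z_{\zeta_J}(\tau)|\ge\frac{\beta}{4N}.$$
\end{lemma}

\begin{proof}
{\bf Step 1: Choice of $z^0$.} The letters $a,b$ denote pumps. The trivial quartets contribute
$-iz_{\xi}\sum_{\xi'}\Gamma_{\xi\xi'}|z_{\xi'}|^2$ to \eqref{res}, where
$$\Gamma_{\xi\xi}=\tfrac k2\,m(\xi,\xi),\qquad\Gamma_{\xi\xi'}=kV(\xi,\xi',\xi',\xi)\quad(\xi'\neq\xi).$$
We have $0<\Gamma_{aa}\sim1$, while $\Gamma_{\xi\xi'}=\OO(D^{-2})$ for different modes of the chain.
For $\mu$ in the box $\frac12\le\Gamma_{aa}\mu_a\le2$ define
$$\nu_a=\sum_b\Gamma_{ab}\mu_b,\qquad\lambda_j=V_j\sqrt{\mu_{a_j}\mu_{b_j}},\qquad
\omega_j=\sum_b\Gamma_{\zeta_jb}\mu_b+n_j(\lambda_j+\lambda_{j+1}),$$
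with $\lambda_0=\lambda_{J+1}=0$. We require
\begin{equation}\label{tune}
\nu_{b_j}=1,\qquad\nu_{a_j}=1+\omega_j-\omega_{j-1}\qquad(1\le j\le J).
\end{equation}
These equations have the form $\Gamma_{aa}\mu_a=1+\OO(D^{-2})$, with right hand sides continuous in $\mu$.
By Brouwer's theorem they have a solution in the box. We set $z^0_a=\sqrt{\mu_a}$ and $z^0_{\zeta_0}=\beta$.

{\bf Step 2: The pumps.} Let $0\le\chi(p)\le1$ have Lipschitz constant $1/\rho$, with $\chi=1$ for
$|p|\le\rho$ and $\chi=0$ for $|p|\ge2\rho$. Put
$$Y=\sum_{\xi\ \text{not a pump}}\chi(p)\frac{|z_{\xi}|^2}k .$$
Then $Y(0)\le\beta^2/3$. We work on the maximal interval $[0,\tau_1]\subset[0,\tau_0]$ on which $Y\le\beta^2$.

A mode that is not a pump will be called \emph{weak} if $|p|\le\rho$, and \emph{remote} otherwise.
The $\ell^2$-norm of $z$ on the weak modes is $\OO(\beta)$. Two facts will be used throughout.
\begin{enumerate}[(A)]
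\item A nontrivial quartet with $V\neq0$ has at most two members that are pumps, and these are different. This follows from
Lemma \ref{coupling}(a) and Proposition \ref{chain}(c).
\item In the equations for the modes with $|p|\le\rho/2$, the terms with a remote factor are
$\OO(\beta^4)$ in $\ell^2$, by Lemma \ref{quadri}. The errors in \eqref{res} are $\OO(\rho/Q)=\OO(\beta^4)$ in
$\ell^2(\{|p|\le2\rho\})$.
\end{enumerate}
By (A) the equation for a pump has no term with exactly two pump factors, and those with three are trivial. Thus
$z_a'=-iz_a\sum_b\Gamma_{ab}|z_b|^2+\OO(\beta^2)$. This implies $|z_a|^2=\mu_a+\OO(\beta^2\tau_0)$, and then
\begin{equation}\label{pump}
z_a'=-iz_a+\OO(D^{-2}),\qquad z_a=\sqrt{\mu_a}\,e^{-i\nu_a\tau}+\OO(\beta^2\tau_0^2).
\end{equation}

{\bf Step 3: Proof of $\tau_1=\tau_0$.} For $0\le\psi(\xi)\le1$ supported in $\{|p|\le2\rho\}$, the symmetries of $V$ give
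$$\Big(\sum\psi\frac{|z_{\xi}|^2}k\Big)'=\frac14\sum_{\rm quartets}(\psi_3+\psi_4-\psi_1-\psi_2)\,V
\operatorname{Im}\big(z_{\xi_1}z_{\xi_2}\overline{z_{\xi_3}z_{\xi_4}}\big)+\OO(\beta^4),$$
where $\psi_j=\psi(\xi_j)$. For $\psi=\chi$ the first factor has modulus at most $2\Delta/\rho$. So by Lemma \ref{quadri} the right hand side is
$\OO(\beta^4)$. Now let $\psi$ be the characteristic function of the set of pumps. Quartets with exactly one pump
contribute $\OO(\beta^3)$. By (A), the only other contribution comes from nontrivial quartets with two
different pumps on the same side. Subtracting the two identities we get
\begin{equation}\label{Y}
Y'=\operatorname{Im}K+\OO(\beta^3),\qquad K=\sum Vz_az_b\overline{z_{\xi_3}z_{\xi_4}},
\end{equation}
where we sum over the nontrivial quartets $(a,b,\xi_3,\xi_4)$ with $a\neq b$.

These quartets have $\Delta\approx D$. So $\xi_3,\xi_4$ are weak, and $K=\OO(D^{-2+\theta}\beta^2)$ by
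Lemma \ref{quadri}. Let $\mathcal E$ be the set of all modes $\xi_3,\xi_4$ occurring in $K$. Their slopes are $\OO(D)$, and by
Proposition \ref{chain}(c) they are farther than $R$ from the slopes of all pumps.

Consider the equations for the modes in $\mathcal E$. By (A) there is no term with three pump factors. Terms with a pump and
a weak factor have $\Delta\ge R$, and terms with three weak factors are $\OO(\beta^3)$. So Lemma \ref{quadri} and (B)
show that $\|z'\|_{\ell^2(\mathcal E)}\la R^{-1}\beta$. Together with \eqref{pump} this yields
$$K'=-2iK+\OO(D^{-2+\theta}R^{-1}\beta^2).$$
Hence by \eqref{Y}
$$\big(Y-\tfrac12\operatorname{Re}K\big)'=\OO(D^{-2+\theta}R^{-1}\beta^2).$$
Since $\tau_0D^{-2+\theta}R^{-1}=D^{2\theta-1/8}$, we conclude that $Y\le\beta^2/2$ on $[0,\tau_1]$. So $\tau_1=\tau_0$.

{\bf Step 4: The signal.} In the equation for $\zeta_j$ there is no term with three pump factors, and those with at
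most one are $\OO(\beta^2)$. By (A) and Proposition \ref{chain}(c), the terms with two pump factors are trivial or come from
the chain. Therefore
\begin{align*}
z_{\zeta_j}'={}&-iz_{\zeta_j}\sum_b\Gamma_{\zeta_jb}|z_b|^2\\
&-in_j\big(V_jz_{a_j}\overline{z_{b_j}}z_{\zeta_{j-1}}
+V_{j+1}z_{b_{j+1}}\overline{z_{a_{j+1}}}z_{\zeta_{j+1}}\big)+\OO(\beta^2),
\end{align*}
where $V_0=V_{J+1}=0$. We insert \eqref{pump} and \eqref{tune}, noting that $\beta\tau_0^2\le1$. For
$x_j=e^{i\omega_j\tau}z_{\zeta_j}$ this gives the discrete Schr\"odinger equation
\begin{equation}\label{lap}
x_j'/n_j=i\lambda_j(x_j-x_{j-1})-i\lambda_{j+1}(x_{j+1}-x_j)+\OO(\beta^2).
\end{equation}
Let $X_j$ be the mean value of $x_j$ over $[0,\tau_0]$. For $1\le j\le J$ we sum \eqref{lap} over the indices less than $j$ and
average in time. As $\lambda_j\approx D^{-2}$, we obtain
$$|X_j-X_{j-1}|\la D^2(\beta\tau_0^{-1}+\beta^2)\la D^{-\theta}\beta .$$
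Summing \eqref{lap} over all indices we find $\sum_jx_j/n_j=\beta/4+\OO(\beta^2\tau_0)$. Consequently
$X_J\sum_jn_j^{-1}=\beta/4+\OO(D^{-\theta}\beta)$. Since $\sum_jn_j^{-1}\le N/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g_N$ be the real trigonometric polynomial with $\widehat{g_N}(\pm\xi^*)=\e z^0_{\xi}$ for $\xi\in W$
and no other frequencies. It has $O(N)$ nonzero coefficients, all with $|k|\le4$ and $|\eta|\sim P$. So
$$\|g_N\|_{0,\sigma_0}\ls N^{1/2}\e P^{\sigma_0}=N^{-1/4}.$$
We define $g=\sum g_N$, where $N$ runs through the powers of two beyond some large $N_0$. The norm of $g$ tends to zero as
$N_0\to\infty$. Since $P=N^B$, the sets $W^*$ belonging to different $N$ are disjoint.

Let $u_0=f+g$ and assume $T^*=\infty$. Let $N$ be a power of two that is large in terms of $f$, and suppose that \eqref{hyp} holds.
Then Lemma \ref{reduction} applies. By \eqref{close} and $f\in H^{0,2}$,
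$$\|z(0)-z^0\|_{\ell^2}\la Q^3P^{-1}+\e^{-1}P^{-2},$$
so the left hand side is less than $\beta^4$. By Lemma \ref{transport} and \eqref{close} there is a time $t\le P^3$ with
$|\widehat u(\zeta_J^*,t)|\ge\e\beta/(8N)\ge P^{-2}$. At this time
$$\|u(t)\|_{s_0,0}\ge(N-1)^{s_0}P^{-2}>N^{s_0/2},$$
contrary to \eqref{hyp}. Thus for all large powers of two
$$\sup_{0\le t\le N^{3B}}\|u(t)\|_{s_0,0}>N^{500B}.$$
It follows that $\sup_{0\le t\le T}\|u(t)\|_{s_0,0}\ge T^{100}$ for all large $T$. Now \eqref{growth} is a consequence of
$\|u\|_{s_0,0}\le\|u\|_{0,0}^{1-s_0/s}\|u\|_{s,0}^{s_0/s}$ and of the conservation of mass.
\end{proof}

\section{Applications to generic solutions}

\begin{proof}[Proof of Theorem \ref{generic}]
The complement of the set in question is the union over $L=1,2,\dots$ of
$$\mathcal F_L=\{u_0\in H^{s,\sigma}:T^*=\infty\text{ and }\|u(t)\|_{s,\sigma}\le L(1+t)^{s/s_0}\text{ for all }t\ge0\}.$$
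Let $u_0$ be a limit of data in $\mathcal F_L$. By continuous dependence its solution obeys the same bound for
$t<T^*$, and this forces $T^*=\infty$. So $\mathcal F_L$ is closed. The function $g$ belongs to $H^{s,\sigma}$ for every $s$. Hence the
data $f+g$ with a trigonometric polynomial $f$ are dense, and by Theorem \ref{main} none of them lies in $\mathcal F_L$.
Baire's theorem gives the claim. The same argument works in $\bigcap_sH^{s,\sigma}$, where we take the union over $L$ and over
the integers $s\ge s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Only the upper bound remains to be shown. As in \cite{G}, let $X_{r,b;\vartheta}$ be the space-time $L^2$-space
with the Fourier weight
$$\lb k\rb^r\lb\tau-\phi(\xi)\rb^b\big(1+\lb\tau-\phi(\xi)\rb\lb k\rb^{-5}\big)^{\vartheta}.$$
By \cite[Lemma 3]{G} there are $b'>-\frac12$ and $\vartheta\in[0,-b']$ such that
\begin{equation}\label{bil}
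\|\pd_x(uv)\|_{X_{-\delta,b';\vartheta}}\ls\|u\|_{X_{-\delta,b;\vartheta}}\|v\|_{X_{-\delta,b;\vartheta}}
\end{equation}
for all $b>\frac12$. Fix $b\in(\frac12,1+b')$. The local theory based on \eqref{bil}, with persistence of regularity,
bounds the $X_{r,b;\vartheta}$-norm of $u$ on $I=[t_0,t_1]$ by $C\|u(t_0)\|_{r,0}$ for $0\le r\le s$. Here the admissible length of $I$
depends only on $s$, $\delta$ and $M(u_0)$.

The derivative of $\|u\|_{s,0}^2$ is a constant multiple of
$$\sum_{\xi_1+\xi_2+\xi_3=0}\Big(\sum_{j=1}^3k_j|k_j|^{2s}\Big)\widehat u(\xi_1)\widehat u(\xi_2)\widehat u(\xi_3).$$
By symmetry we may assume that $|k_3|$ is the smallest frequency. Then the symbol is $O(|k_3||k_1|^s|k_2|^s)$.
We integrate over $I$ and attach the characteristic function of $I$ to the third factor. It is a bounded multiplier on
$X_{\delta,-b';0}$, because $0\le-b'<\frac12$. The dual form of \eqref{bil} and interpolation with the mass now give
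$$\|u(t_1)\|_{s,0}^2-\|u(t_0)\|_{s,0}^2\ls\|u(t_0)\|_{\delta,0}\|u(t_0)\|_{s-\delta,0}^2\ls\|u(t_0)\|_{s,0}^{2-\delta/s}.$$
So $\|u\|_{s,0}^{\delta/s}$ increases by at most a constant on each such interval, which proves the bound.
\end{proof}

\end{document}
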